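# Lattice polytopes with edges of length at least d − 1 have the integer decomposition property

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the conjecture of Song and Zhu that a $d$-dimensional lattice polytope whose edges all have lattice length at least $d-1$ has the integer decomposition property. Equivalently, an ample line bundle on a projective toric $d$-fold with degree at least $d-1$ on every invariant curve is projectively normal. The bound is sharp, and the best previous general bound was $2d(d+1)$. The same method determines Gubeladze's convex-normality threshold. It also proves Oda's normality conjecture, in every dimension, for smooth polytopes without triangular faces.

## 1. Introduction

Let $M=\mathbb Z^d$. A lattice polytope $P\subset\mathbb R^d$ has the *integer decomposition property* (IDP) if
$$(k+1)P\cap M=(P\cap M)+(kP\cap M)\qquad\text{for all }k\ge1 .$$
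If $e\in M$ is primitive and $l>0$, the segment $[x,x+le]$ has *length* $l$. We write $\Delta_k=\operatorname{conv}(0,e_1,\dots,e_k)$ for the standard simplex. Faces are always nonempty, and a polytope is a face of itself.

### Previous results

The classical result concerns dilations.

**Dilation theorem** ([EW], [BGT, 1.3.3]). *If $A\subset\mathbb R^d$ is a lattice polytope and $s\ge\max(1,d-1)$ is an integer, then $sA$ has the IDP.*

Its proof does not apply when the edges are long but have unrelated lengths. The problem of long edges was raised at Oberwolfach in 2007 [HHM, p. 2310]. The following was known.

- Gubeladze [Gu] proved that edges of length at least $4d(d+1)$ imply the IDP, and that $d(d+1)$ suffices for simplices.
- Haase and Hofmann [HH] lowered the general bound to $2d(d+1)$.
- González and Zhu [GZ] proved that edges of length at least $d-1$ imply the weaker property of very ampleness.
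- Song and Zhu conjectured that $d-1$ suffices for the IDP [SWZ, Conjecture 1.1]. Song, Wen and Zhu [SWZ] proved this for 3-simplices, and for 4-simplices with no edge of length 5.

To our knowledge no subquadratic bound was known, and the conjecture was open for every $d\ge3$.

A lattice polytope is *smooth* if the primitive edge vectors at each vertex form a lattice basis. Oda's conjecture [Od] says that smooth polytopes have the IDP. It was proved in dimension three in 2026; see Curtis and Liu [CL], who shorten an earlier AI-generated proof communicated by Michałek. In arbitrary dimension it is known only for special families, such as combinatorial products of simplices [PS].

### New results

**Theorem A.** *Let $P\subset\mathbb R^d$ be a $d$-dimensional lattice polytope whose edges all have length at least $d-1$. Then $P$ has the IDP.*

The polytope need not be simple. For $d\ge 3$ the bound cannot be lowered (Section 6).

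One more unit of length gives a statement about real points and pairs of polytopes.

**Theorem B.** *Let $P,Q\subset\mathbb R^d$ be $d$-polytopes with the same rational normal fan, and suppose that all their edges have length at least $d$. Then*
$$P+Q=\bigcup_{v\text{ vertex of }P}\bigl(P\cap(v+M)\bigr)+Q .$$
*In particular, if $P$ and $Q$ are lattice polytopes, then $(P+Q)\cap M=(P\cap M)+(Q\cap M)$.*

Thus on any projective toric $d$-fold, the map $H^0(L)\otimes H^0(L')\to H^0(L\otimes L')$ is surjective whenever $L$ and $L'$ have degree at least $d$ on all invariant curves.

Gubeladze introduced a threshold $\mathfrak{cn}(d,k)$ for $k$-convex-normality. He proved $\mathfrak{cn}(d,k)\le d(d+1)k$ and left open whether it is bounded in $k$ [Gu]. We deduce in Section 6 that $\mathfrak{cn}(d,k)=d$ for every $k>2$.

For smooth polytopes only certain edges need to be long. Call a face a *small simplex* if it is lattice equivalent to $l\Delta_k$ with $1\le l<k$.

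**Theorem C.** *Let $P,Q\subset\mathbb R^d$ be smooth lattice $d$-polytopes with the same normal fan, neither of which has a small simplex as a face. Then $P+Q=(P\cap M)+Q$, and $P$ has the IDP. In particular, Oda's conjecture holds for every smooth polytope with no triangular 2-face.*

This includes all smooth polytopes whose normal fan is a flag complex. We do not prove Oda's conjecture in general.

### Method

One step of our proof resembles the method of Artebani and Pérez Garbayo [AP] for bounding the degrees of generators of Cox rings. They split off from a nef class a few divisors whose common zeros are under control. The Koszul complex of these divisors, together with vanishing for the remaining nef classes, shows that no generator is needed in that degree.

We split off the binomials $\chi^{g_1}-1,\dots,\chi^{g_r}-1$ attached to a lattice parallelepiped. No single parallelepiped suits all parts of a polytope, so we mix several with fractional weights. A fractional mixture has no Koszul complex, but its multiplier ideal plays the same role (Section 2). Mixing makes the resulting sets of decomposable points *convex*. We get one such set for each face, and a degree argument shows that these sets cover (Section 3). A lemma on polygons saves the last unit of length (Section 4).

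Several ingredients come from elsewhere. Vanishing theorems were applied to projective normality in [BEL], and local positivity is related to the geometry of numbers in [AI]. Corner parallelepipeds and convex normality are from [Gu]. Dilated subpolytopes at vertices are used in [SWZ]. Lemma 3.1 is a variant of the Knaster–Kuratowski–Mazurkiewicz lemma, and Lemma 5.1 is in the spirit of [Mu].

## 2. Averages of parallelepipeds

Let $V\subset\mathbb R^d$ be a rational linear subspace of dimension $r$. A *$V$-box* is a parallelepiped
$$\Pi=[0,g_1]+\dots+[0,g_r],$$
where $g_1,\dots,g_r\in V\cap M$ are linearly independent. They need not generate $V\cap M$. For $r=0$ the only box is $\{0\}$.

An *averaged $V$-box* is a finite Minkowski sum $Z=\sum_j\lambda_j\Pi_j$ of $V$-boxes, with $\lambda_j\ge0$ and $\sum_j\lambda_j=1$.

**Proposition 2.1.** *If $Z$ is an averaged $V$-box and $p\in V$, then $p+Z$ contains a point of $M$.*

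We use three standard facts about the multiplier ideal $\mathcal J(\Theta)$ of an effective $\mathbb Q$-divisor $\Theta$ on a smooth complex variety $X$.

- **(J1)** Its formation commutes with restriction to open sets. It is trivial if, on a log resolution $\mu:Y\to X$, all coefficients of $\mu^*\Theta-K_{Y/X}$ are less than 1. This follows from the definition.
- **(J2)** It is nontrivial at $x$ if $\operatorname{mult}_x\Theta\ge\dim X$ [La, Proposition 9.3.2].
- **(J3)** (Nadel vanishing.) If $X$ is projective, $L$ is an integral divisor, and $L-\Theta$ is nef and big, then $H^1(X,\mathcal O_X(K_X+L)\otimes\mathcal J(\Theta))=0$ [La, Theorem 9.4.8].

*Proof of Proposition 2.1.* We may assume $r\ge1$, and we identify $V\cap M$ with $\mathbb Z^r$. It suffices to prove the following.

> If $p$, the $\lambda_j$ and $\varepsilon\in(0,1/r)$ are rational, then
> $$W=p+(1-\varepsilon)Z+(r+1)\varepsilon\Delta_r$$
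> contains a lattice point.

Indeed, approximate the given $p$ and $\lambda_j$ by rational data and let $\varepsilon\to0$. The resulting lattice points form a bounded sequence. Some point occurs infinitely often, and it lies in the closed set $p+Z$.

*Step 1: a divisor on the torus.* Let $T=(\mathbb C^*)^r$, with coordinates $t_1,\dots,t_r$ and identity $\mathbf 1$. Write $\Pi_j=\sum_i[0,g_{ji}]$ and put
$$f_j=\prod_{i=1}^r(\chi^{g_{ji}}-1),\qquad B_j=\operatorname{div}_T(f_j).$$
The Newton polytope of $f_j$ is $\Pi_j$. The map $(\chi^{g_{j1}},\dots,\chi^{g_{jr}}):T\to T$ is étale. Hence $B_j$ is a reduced simple normal crossing divisor with multiplicity $r$ at $\mathbf 1$.

Let $H$ be the divisor of a general linear combination of $t_1-1,\dots,t_r-1$. This polynomial has Newton polytope $\Delta_r$. Set
$$\Theta=(1-\varepsilon)\sum_j\lambda_jB_j+r\varepsilon H .$$
Then $\operatorname{mult}_{\mathbf 1}\Theta=r$, so $\mathcal J(\Theta)$ is nontrivial at $\mathbf 1$ by (J2).

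We claim that it is trivial on $T\setminus\{\mathbf 1\}$. Let $\mu:Y\to T$ be a log resolution of $\sum_jB_j$. A reduced simple normal crossing divisor is log canonical, so each $\mu^*B_j-K_{Y/T}$ has coefficients at most 1. Since $K_{Y/T}\ge0$, the divisor
$$(1-\varepsilon)\sum_j\lambda_j\mu^*B_j-K_{Y/T}$$
has coefficients at most $1-\varepsilon$. The linear system of $H$ has no base points on $T\setminus\{\mathbf 1\}$. By Bertini's theorem, over this open set $\mu^*H$ is smooth and transverse to all strata of the normal crossing divisor on $Y$. Its coefficient is $r\varepsilon<1$, so (J1) gives the claim.

*Step 2: compactification.* Choose a smooth projective toric variety $X\supset T$ whose fan refines the normal fans of $\Delta_r$ and of all the $\Pi_j$. Let $u_\rho$ be its primitive ray generators and $D_\rho$ the corresponding divisors. For a rational polytope $N$ put
$$D_N=-\sum_\rho\Bigl(\min_{y\in N}\langle y,u_\rho\rangle\Bigr)D_\rho .$$
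This assignment respects Minkowski sums and positive scaling, and $D_{\{p\}}\sim_{\mathbb Q}0$.

If a Laurent polynomial $f$ has Newton polytope $N$, then the closure of $\operatorname{div}_T(f)$ is $\operatorname{div}_X(f)+D_N$. The closure $\overline\Theta$ of $\Theta$ therefore satisfies
$$D_W-\overline\Theta\sim_{\mathbb Q}\varepsilon D_{\Delta_r}.$$
The right side is nef and big, because $D_{\Delta_r}$ is the pullback of a hyperplane under a birational morphism $X\to\mathbb P^r$.

*Step 3: vanishing.* Write $D_W=\sum a_\rho D_\rho$, and put
$$L=\lceil D_W\rceil,\qquad \Theta'=\overline\Theta+(L-D_W).$$
Then $\Theta'$ is effective, $\Theta'|_T=\Theta$, and $L-\Theta'$ is nef and big.

Let $S$ be the subscheme defined by $\mathcal J(\Theta')$. By (J3), the restriction map
$$H^0(X,K_X+L)\longrightarrow H^0\bigl(S,(K_X+L)|_S\bigr)$$
is surjective. By Step 1, $\mathbf 1$ is an isolated point of $S$, so the target is nonzero. Hence $H^0(X,K_X+L)\neq0$.

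This space is spanned by characters, and $K_X=-\sum D_\rho$. So there is $y\in\mathbb Z^r$ with
$$\langle y,u_\rho\rangle\ge1-\lceil a_\rho\rceil>-a_\rho\qquad\text{for all }\rho .$$
The $u_\rho$ include the inner facet normals of $W$, so $y\in W$. ∎

## 3. Covering by convex sets

**Lemma 3.1.** *Let $R\subset\mathbb R^d$ be a $d$-polytope, and let a convex set $C_G\subset\mathbb R^d$ be given for each face $G$ of $R$. Suppose that for every chain of faces $G_0\subsetneq\dots\subsetneq G_t$ with $t\ge0$,*
$$C_{G_0}\cap\dots\cap C_{G_t}\cap G_t\ne\emptyset .$$
*Then $R\subset\bigcup_GC_G$.*

*Proof.* For each chain $\sigma$ choose a point $m_\sigma$ in the displayed intersection. The vertices $b_\sigma$ of the second barycentric subdivision of $R$ are indexed by the chains $\sigma$. Its simplices correspond to nested families of chains $\sigma_0\subsetneq\dots\subsetneq\sigma_q$. Define $\varphi:R\to R$ by $\varphi(b_\sigma)=m_\sigma$, extended affinely on each simplex.

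Consider the simplex given by $\sigma_0\subsetneq\dots\subsetneq\sigma_q$, and pick $G\in\sigma_0$. All the points $m_{\sigma_i}$ lie in $C_G$, so the image of the simplex does too. Thus $\varphi(R)\subset\bigcup_G C_G$.

If $b_\sigma$ lies in a face $G$, then all members of $\sigma$ are faces of $G$, so $m_\sigma\in G$. Hence $\varphi(G)\subset G$ for every face $G$. The straight-line homotopy from $\varphi$ to the identity is therefore a homotopy of self-maps of the pair $(R,\partial R)$. So $\varphi$ has degree one and is surjective. ∎

Now let $P,Q$ be $d$-polytopes with the same rational normal fan. For a face $F$ of $P$, let $F'$ be the corresponding face of $Q$, and let $V_F$ be the linear space parallel to $F$. The map $F\mapsto F+F'$ identifies the face posets of $P$ and $P+Q$. Define
$$K_F=\{a+b:\ a+Z\subset F\text{ and }b-Z\subset Q\text{ for some averaged }V_F\text{-box }Z\}.$$

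**Lemma 3.2.** *The set $K_F$ is convex. For every vertex $v$ of $F$,*
$$K_F\subset\bigl(F\cap(v+M)\bigr)+Q .$$

*Proof.* A convex combination of two triples $(a,b,Z)$ as in the definition is again such a triple. This gives convexity.

Given a triple, we have $a\in F$ because $0\in Z$, and so $a-v\in V_F$. By Proposition 2.1 there is $z\in Z$ with $a+z\in v+M$. Then $a+b=(a+z)+(b-z)$, where $a+z\in F$ and $b-z\in Q$. ∎

Call $g_1,\dots,g_n\in M$ *adapted* to a chain $F_0\subsetneq\dots\subsetneq F_t$ if $n=\dim F_t$ and, for each $i$, the first $\dim F_i$ of these vectors form a basis of the vector space $V_{F_i}$.

**Lemma 3.3.** *Let $g_1,\dots,g_n$ be adapted to a chain $F_0\subsetneq\dots\subsetneq F_t$ of faces of $P$, and put $\Pi=\sum_h[0,g_h]$. Let $v$ be a vertex of $F_0$, and let $v'$ be the corresponding vertex of $Q$. If $v+\Pi\subset P$ and $v'+\Pi\subset Q$, then*
$$v+v'+g_1+\dots+g_n\in K_{F_0}\cap\dots\cap K_{F_t}\cap(F_t+F_t').$$

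*Proof.* Put $a=v$ and $b=v'+\sum_hg_h$. Then $a\in F_t$ and $b\in Q\cap\operatorname{aff}F'_t=F'_t$.

For each $i$, let $Z_i$ be the box spanned by the first $\dim F_i$ vectors. Then
$$a+Z_i\subset P\cap\operatorname{aff}F_i=F_i,\qquad b-Z_i\subset v'+\Pi\subset Q .$$
So $a+b\in K_{F_i}$. ∎

**Proposition 3.4.** *Suppose that for each vertex $v$ of $P$, and each parallelepiped $\Pi$ spanned by linearly independent primitive edge vectors at $v$, we have $v+\Pi\subset P$ and $v'+\Pi\subset Q$. Then*
$$P+Q=\bigcup_v\bigl(P\cap(v+M)\bigr)+Q .$$

*Proof.* Given a chain $F_0\subsetneq\dots\subsetneq F_t$, choose a vertex $v$ of $F_0$. The edges of $F_i$ at $v$ span $V_{F_i}$. So we can successively choose primitive edge vectors at $v$ that are adapted to the chain.

By Lemma 3.3, the sets $C_{F+F'}=K_F$ satisfy the hypothesis of Lemma 3.1. They therefore cover $P+Q$, and Lemma 3.2 gives the inclusion $\subset$. The other inclusion is trivial. ∎

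*Proof of Theorem B.* The primitive edge vectors at $v$ and at $v'$ are the same. Let $g_1,\dots,g_n$ be linearly independent ones. Since $n\le d$,
$$\sum_h[0,g_h]\subset\operatorname{conv}(0,dg_1,\dots,dg_n)\subset(P-v)\cap(Q-v').$$
Now apply Proposition 3.4. ∎

## 4. Proof of Theorem A

With edges of length $s=d-1$, corner parallelepipeds may not fit in $P$. We use the dilation theorem at faces whose edge lengths are all divisible by $s$. Along any other edge, the next lemma supplies enough room for a parallelepiped.

**Lemma 4.1.** *Let $s$ be a positive integer, and let $\Phi$ be a lattice polygon whose edges have length at least $s$. Let $[0,le]$ be an edge of $\Phi$, with $e$ primitive and $s\nmid l$. Then there is a lattice vector $g\notin\mathbb Re$ such that $sg\in\Phi$ and at least one of the following holds:*

- *(a) $(s+1)g\in\Phi$;*
- *(b) $s(e+g)\in\Phi$.*

*Proof.* Let $e'$ be the other primitive edge vector at $0$. If that edge has length at least $s+1$, take $g=e'$. So assume that it has length exactly $s$.

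Choose lattice coordinates in which $e=(1,0)$ and $e'=(-j,c)$, with $0\le j<c$. Put
$$g=(0,1),\qquad A=\tfrac1s\Phi,\qquad \theta=\tfrac{s+1}{s}\in(1,2].$$
Then $e'$ is a vertex of $A$. Since $l\ge s+1$, we have $\theta e\in A$. Also
$$g=\frac{e'+je}{c}\in\operatorname{conv}(0,e,e')\subset A,$$
so $sg\in\Phi$. Suppose that both (a) and (b) fail, that is, $\theta g\notin A$ and $e+g\notin A$.

We claim that *every lattice point $w=(x,y)\in A$ with $y\ge1$ satisfies $x+y=1$.*

If $x\ge1$, then
$$e+g=\frac{w+(y-1)e+(x-1)g}{x+y-1}$$
is a convex combination of points of $A$, which is excluded. So $x\le0$.

Since $w$ lies in the cone spanned by $e$ and $e'$, we have $x\ge-jy/c>-y$. Thus $x+y\ge1$.

The segment from $w$ to $\theta e$ meets the vertical axis at the point
$$\frac{y}{|x|+\theta}\cdot\theta g .$$
If $x+y\ge2$, then $y\ge|x|+2\ge|x|+\theta$. Since $0\in A$, this gives $\theta g\in A$, which is excluded. The claim follows.

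Let $E$ be the edge of $A$ at $e'$ other than $[0,e']$, and let $f$ be its primitive direction from $e'$. It has length at least 1, so $w=e'+f$ is a lattice point of $E$.

If the second coordinate of $w$ is positive, the claim puts both $e'$ and $w$ on the line $x+y=1$. This line then supports $A$. That is impossible, because it strictly separates the points $0$ and $\theta e$ of $A$.

Otherwise $w$ lies on the edge $[0,\frac ls e]$ of $A$. It is then a common point of two distinct edges, hence a vertex. Since $0\notin E$, we get $w=\frac lse$. But this is not a lattice point, a contradiction. ∎

*Proof of Theorem A.* The case $d=1$ is trivial. Let $d\ge2$ and $s=d-1$. Fix $k\ge1$, and use the notation of Section 3 with $Q=kP$. Thus $F+F'=(k+1)F$.

*Step 1: the convex sets.* Call a face $F$ of $P$ *divisible* if the lengths of all its edges are multiples of $s$. Vertices are divisible, and faces of divisible faces are divisible.

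The graph of a polytope is connected, so all vertices of a divisible face $F$ are congruent modulo $sM$. Choose any vertex $v$ of $F$ and set
$$P_F=\operatorname{conv}\bigl(P\cap(v+sM)\bigr).$$
This does not depend on $v$. It has the form $v+sA$ for a lattice polytope $A$, so it has the IDP by the dilation theorem. Define
$$C_F=\begin{cases}(k+1)P_F&\text{if }F\text{ is divisible},\\ K_F&\text{otherwise.}\end{cases}$$

Each $C_F$ is convex, and
$$C_F\cap M\subset(P\cap M)+(kP\cap M).$$
For divisible $F$ this follows from the IDP of $P_F\subset P$. For the other faces it follows from Lemma 3.2.

By Lemma 3.1, it remains to prove that for each chain $F_0\subsetneq\dots\subsetneq F_t$,
$$C_{F_0}\cap\dots\cap C_{F_t}\cap(k+1)F_t\neq\emptyset.\tag{1}$$
If all the $F_i$ are divisible, take the point $(k+1)v$ for a vertex $v$ of $F_0$. Otherwise let $F_j$ be the first face in the chain that is not divisible. Then none of $F_j,\dots,F_t$ is divisible.

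*Step 2: choice of a vertex and an edge.* Start at a vertex of $F_0$. In the graph of $F_j$, take a shortest path to an endpoint of a non-divisible edge of $F_j$. Call this edge $E$ and this endpoint $v$. The path uses only divisible edges. So for each $i<j$, the vertex $v$ is congruent modulo $sM$ to the vertices of $F_i$.

Translate $P$ so that $v=0$. Then
$$P_{F_i}=\operatorname{conv}(P\cap sM)\qquad\text{for }i<j.\tag{2}$$
Let $g_1$ be the primitive vector along $E$. The length of $E$ is at least $s$ and is not equal to $s$, so $(s+1)g_1\in P$.

*Step 3: adapted vectors.* Put $n=\dim F_t$. Project along $\mathbb Rg_1$. The edge $E$ maps to a vertex of the image of $P$. The faces of the image through this vertex correspond to the faces of $P$ containing $E$, with dimension lowered by one.

By choosing edges at this vertex successively, we obtain 2-faces $\Phi_2,\dots,\Phi_n$ of $P$ containing $E$ such that
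$$V_{F_i}=\mathbb Rg_1+\sum_{2\le h\le\dim F_i}V_{\Phi_h}\qquad\text{for }j\le i\le t .$$
Apply Lemma 4.1 to each $\Phi_h$ and its edge $E$, and call the resulting vector $g_h$. Then $g_1,\dots,g_n$ are adapted to $F_j\subsetneq\dots\subsetneq F_t$, and $sg_h\in P$ for all $h$.

*Step 4: the parallelepiped fits.* We show that $\Pi=\sum_h[0,g_h]$ lies in $P$. It suffices to check its vertices $g_I=\sum_{h\in I}g_h$, for $I\subset\{1,\dots,n\}$. Since $0\in P$, a sum of at most $q$ points of $\frac1qP$ lies in $P$.

Suppose first that (a) holds for all $h\ge2$. Then every $g_h$, including $g_1$, lies in $\frac1{s+1}P=\frac1dP$. Since $|I|\le d$, we get $g_I\in P$.

Otherwise (b) holds for some $h_0\ge2$. Then $g_1+g_{h_0}$ and all the $g_h$ lie in $\frac1sP$. If $|I|\le s$, then $g_I\in P$ at once. If $|I|=s+1=d$, then $I$ contains both $1$ and $h_0$. Merging these two terms writes $g_I$ as a sum of $s$ points of $\frac1sP$, so again $g_I\in P$.

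*Step 5: the common point.* Put $m=g_1+\dots+g_n$. We have $\Pi\subset P\subset kP$. Lemma 3.3, applied to the chain $F_j\subsetneq\dots\subsetneq F_t$, gives
$$m\in C_{F_j}\cap\dots\cap C_{F_t}\cap(k+1)F_t .$$

For $i<j$, the polytope $P_{F_i}$ contains $0$ and all the $sg_h$, by (2). Since $n\le d\le2s$,
$$m\in\tfrac nsP_{F_i}\subset(k+1)P_{F_i}=C_{F_i}.$$
This proves (1), and with it the theorem. ∎

## 5. Smooth polytopes

Let $X$ be a smooth projective toric $d$-fold with fan $\Sigma$. Its cone of curves is generated by invariant curves. So a divisor is nef if it is nonnegative on each invariant curve that spans an extremal ray [CLS, §6.3].

Let $C$ be such a curve. Let $u_1,\dots,u_{d-1}$ be the primitive generators of its cone. Let $u_0$ and $u_d$ be the remaining generators of the two adjacent maximal cones. There is a relation
$$\sum_{i=0}^db_iu_i=0,\qquad b_0=b_d=1 .$$
The divisor of $u_i$ has degree $b_i$ on $C$, and all other invariant prime divisors have degree zero [CLS, §6.4].

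We use a theorem of Reid [Re, §2]: *since $C$ spans an extremal ray, for each $i$ with $b_i>0$ the cone generated by $\{u_h:h\ne i\}$ belongs to $\Sigma$.*

**Lemma 5.1.** *Let $P$ be a smooth lattice $d$-polytope with no small simplex as a face. If $g_1,\dots,g_d$ are the primitive edge vectors at a vertex $v$, then $v+\sum_h[0,g_h]\subset P$.*

*Proof.* Let $X$ be the toric variety of $P$, and let $L$ be the invariant ample divisor with polytope $P$. Let $D_1,\dots,D_d$ be the divisors of the facets through $v$, numbered so that their inner normals form the basis dual to $g_1,\dots,g_d$.

For $I\subset\{1,\dots,d\}$ put $D_I=\sum_{h\in I}D_h$. It suffices to show that $L-D_I$ is nef. In that case its polytope, which is contained in $P$, contains the point determined by the normal cone of $v$. That point is $v+\sum_{h\in I}g_h$.

Let $C$ be an extremal invariant curve, with the notation above. Put $J=\{i:b_i>0\}$ and $|J|=k+1$, so that $k\ge1$. The determinant of $\{u_h:h\neq i\}$ is $\pm b_i$. Reid's theorem and smoothness therefore give $b_i=1$ for all $i\in J$.

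Let $\gamma\in\Sigma$ be the cone generated by $\{u_i:i\notin J\}$. Modulo the span of $\gamma$, the vectors $u_i$ with $i\in J$ sum to zero, and any $k$ of them form a lattice basis. By Reid's theorem, the star of $\gamma$ is the fan of $\mathbb P^k$. The corresponding face of $P$ contains the edge of $C$, so it is lattice equivalent to $(L\cdot C)\Delta_k$. By hypothesis, $L\cdot C\ge k$.

The vectors $u_i$ with $i\in J$ do not generate a cone of $\Sigma$. If they did, the point
$$\sum_{i\in J}u_i=\sum_{i\notin J}|b_i|u_i$$
would lie both in the relative interior of that cone and in $\gamma$. That cone would then be a face of $\gamma$, which is false.

The rays of the divisors in $D_I$ do generate a cone of $\Sigma$. So at most $k$ of them are among the $u_i$ with $i\in J$. Thus $D_I\cdot C\le k\le L\cdot C$, and $L-D_I$ is nef. ∎

*Proof of Theorem C.* Lemma 5.1 and Proposition 3.4 give $P+Q=(P\cap M)+Q$. The dilations $kP$ have no small simplex as a face either, so taking $Q=kP$ gives the IDP. Finally, a small simplex has dimension at least two, and so it has a triangular 2-face. ∎

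## 6. Sharpness

**Theorem A.** We recall the standard example (cf. [EW]). For $d\ge3$ let
$$w=(1,\dots,1,d-1),\qquad A=\operatorname{conv}(0,e_1,\dots,e_{d-1},w),\qquad P=(d-2)A .$$
All edges of $P$ have length at least $d-2$. The lattice point
$$m=(1,\dots,1)=\tfrac1{d-1}w+\tfrac{d-2}{d-1}(e_1+\dots+e_{d-1})$$
has coefficient sum $d-2+\frac1{d-1}$, so it lies in $2P$.

Every lattice point of $\mathbb R_{\ge0}A$ with last coordinate 1 has all coordinates at least 1. Its coefficient sum is therefore at least that of $m$, and it does not lie in $P$. Hence $m$ is not a sum of lattice points of $P$.

**Theorem B.** Let $P=d\Delta_d$ and $Q=l\Delta_d$ with $0<l<d$. Choose $\varepsilon>0$ with $d(1-\varepsilon)>l$, and put $m=(1-\varepsilon,\dots,1-\varepsilon)\in P+Q$. If $y\in M$ and $m-y$ has nonnegative coordinates, then these coordinates sum to at least $d(1-\varepsilon)$. So $m\notin M+Q$.

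**Convex normality.** Following [Gu], a rational polytope $R$ is *$k$-convex-normal* if, for all rational $c\in[2,k]$,
$$cR=\bigcup_{v\text{ vertex of }R}\Bigl((c-1)R\cap\bigl((c-1)v+M\bigr)\Bigr)+R .$$
The number $\mathfrak{cn}(d,k)$ is the infimum of those $l$ for which every rational $d$-polytope with edges of length at least $l$ is $k$-convex-normal.

**Corollary 6.1.** *For all $d\ge1$ and all rational $k>2$, we have $\mathfrak{cn}(d,k)=d$.*

*Proof.* Theorem B, applied to the pair $((c-1)R,\,R)$, gives $\mathfrak{cn}(d,k)\le d$.

Conversely, take any rational $l<d$ so close to $d$ that $c=1+d/l\le k$. Put $R=l\Delta_d$. Then $(c-1)R=d\Delta_d$, and the preceding example shows that $R$ is not $k$-convex-normal. ∎
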